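\documentclass[11pt]{article}
\title{\textbf{On stationary vacuum spacetimes with prescribed conformal infinity}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newenvironment{pf}[1][Proof]{\par\noindent{\it #1.} }{\hfill$\Box$\par\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bRic}{\overline{Ric}}
\begin{document}
\maketitle

\begin{abstract}
We prove that every stationary Lorentzian metric on $\R\times S^2$ with timelike Killing field and spacelike time slices is the conformal infinity of a geodesically complete, horizon-free, stationary solution of $Ric(g_M)=-3g_M$ on $\R^4$. No smallness, axial symmetry or curvature sign is assumed. We also prove that these solutions form a compact set when the data at infinity range over a compact set.
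\end{abstract}

\section{Introduction}

A vacuum spacetime with negative cosmological constant is a Lorentzian 4-manifold $(M,g_M)$ which satisfies, after scaling,
\begin{equation}\label{EE}
Ric(g_M)=-3g_M.
\end{equation}
We call it stationary if it has a Killing field which is timelike everywhere. The basic example is anti-de Sitter space, whose conformal infinity is the round cylinder $\R\times S^2$.

This paper concerns the Dirichlet problem at infinity for stationary solutions. Let $B$ be the open unit ball of $\R^3$ and $S=\partial B$. Up to a conformal factor, a $t$-independent Lorentzian metric on $\R\times S$ with $\partial_t$ timelike is
\begin{equation}\label{bd}
\gamma=-(dt+\vartheta)^2+h,
\end{equation}
where $h$ is a Riemannian metric and $\vartheta$ is a 1-form on $S$. The spheres $t=const.$ are spacelike exactly when $\|\vartheta\|:=\max|\vartheta|_h<1$. A \emph{filling} of $(h,\vartheta)$ is a solution of (\ref{EE}) on $M=\R\times B$ of the form
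\begin{equation}\label{fill}
g_M=z^{-2}\big(-(dt+\theta)^2+\bar g\big),
\end{equation}
where the Riemannian metric $\bar g$, the 1-form $\theta$ and the defining function $z$ are smooth on $\bar B$, and $(\bar g,\theta)$ restricts to $(h,\vartheta)$ on $TS$. Fillings are considered up to \emph{gauge transformations} $(t,x)\mapsto(t+f(x),\phi(x))$ with $f=0$ and $\phi=id$ on $S$. Put
\[
m=\sup_c\frac{1}{\bar L(c)}\int_c\theta,
\]
where $c$ runs over closed curves in $\bar B$ and $\bar L$ is $\bar g$-length. We call the filling \emph{causal} if $m<1$. This means that $\R\times\bar B$ has a spacelike cross-section, and so is globally hyperbolic as a manifold with boundary.

Our main result is the following.

\begin{thm}\label{t1}
Every smooth pair $(h,\vartheta)$ on $S^2$ with $\|\vartheta\|<1$ has a causal filling, and this filling is geodesically complete. If $(h,\vartheta)$ is invariant under the rotations about an axis, the filling can be chosen axisymmetric.
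\end{thm}

We make no claim of uniqueness.

In the static case $\vartheta=0$, Anderson, Chru\'sciel and Delay \cite{ACD} obtained fillings of static boundary metrics with nonnegative scalar curvature. In the same paper they proposed the Dirichlet problem for stationary, non-static metrics. Chru\'sciel and Delay \cite{CD} solved it for small $\vartheta$ near a non-degenerate static solution; see also \cite{CDK}. Theorem \ref{t1} removes both the sign condition and the smallness.

For large rotation the evidence has been numerical. Markevi\v{c}i\=ut\.e and Santos \cite{MS} and Crisford, Horowitz and Santos \cite{CHS} found axisymmetric families which end at a finite amplitude, but only after $\partial_t$ has become spacelike somewhere at infinity. For the boundary metrics
\[
-dt^2+2\varepsilon\cos\chi\sin^2\chi\,dt\,d\varphi+d\chi^2+\sin^2\chi\,d\varphi^2,
\]
it was conjectured in \cite[\S8]{MS} that a horizon-free solution exists for every $\varepsilon$. This is a special case of Theorem \ref{t1}.

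The argument of \cite{ACD} passes to a Riemannian Einstein metric and uses Anderson's degree theory \cite{A2}. Recent compactness and continuation results for Riemannian Einstein metrics with infinity of positive Yamabe type can be found in \cite{CG,Lo,MWYZ}. That route is not available here, since the substitution $t\to it$ makes a rotating metric complex. We derive Theorem \ref{t1} from the next two results, which are proved in Lorentzian signature. The first is a maximum principle for the rotation.

\begin{thm}\label{t2}
Every causal filling of a pair with $\|\vartheta\|<1$ satisfies $m\le\|\vartheta\|$.
\end{thm}

\begin{thm}\label{t3}
Let $\mathcal D$ be a $C^\infty$-compact set of pairs with $\|\vartheta\|<1$. There is $C=C(\mathcal D)$ such that every causal filling of a pair in $\mathcal D$ satisfies
\begin{equation}\label{main}
z\le C,\qquad |W|_{\hat g}\le Cz^3,
\end{equation}
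where $W$ is the Weyl tensor of $g_M$ and $\hat g=z^{-2}((dt+\theta)^2+\bar g)$. Up to gauge transformations, these fillings form a sequentially compact set in $C^\infty(\bar B)$.
\end{thm}

We use B.-L. Chen's local curvature estimate \cite{Ch}, which extends that of Anderson \cite{A1} to a nonzero cosmological constant. It bounds the curvature, but it allows two degenerations. Curvature could concentrate at conformal infinity, and a cusp or a degenerate horizon could form inside. To exclude them we use the observation that replacing $\theta$ by $\kappa\theta$, $\kappa>1$, adds a nonnegative tensor to the Ricci curvature, and that this tensor controls the twist.

Section 2 collects the field equations. Theorem \ref{t2} is proved in Section 3. Sections 4 and 5 exclude the two degenerations and prove Theorem \ref{t3}. Theorem \ref{t1} is proved in Section 6.

\section{Stationary spacetimes and their associated metrics}

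\subsection{The reduced equations}

For a filling put $u=1/z$ and $g=u^2\bar g$, so that $g_M=-u^2(dt+\theta)^2+g$. Both $g$ and $\hat g$ are complete. Unbarred operations refer to $g$ and barred ones to $\bar g$. Let
\[
p=d\log u,\qquad q=\tfrac12u*d\theta,\qquad P=u^{-1}\nabla^2u-g.
\]
By \cite[\S2.3, \S5.1]{Ch}, equation (\ref{EE}) is equivalent to
\begin{equation}\label{red}
\begin{split}
&Ric(g)=u^{-1}\nabla^2u-3g+2(q\otimes q-|q|^2g),\\
&\Delta u=(3-2|q|^2)u,\qquad d(u^2q)=0.
\end{split}
\end{equation}

\begin{thm}[Chen {\cite[Theorems 5.3, 5.6]{Ch}}]\label{chen}
For a stationary solution of (\ref{EE}) with $\hat g$ complete, $|p|$ and $|q|$ are bounded by a universal constant. The tensors $Rm(g)$, $Rm(g_M)$ and their covariant derivatives, measured with $g$ and $\hat g$, are bounded by constants depending only on the order.
\end{thm}

The curvature formulas \cite[\S2.2]{Ch} express $\nabla p$ and $\nabla q$ through curvature and quadratic terms in $p,q$. So all derivatives of $p,q$ are universally bounded too. The same formulas give
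\begin{equation}\label{WP}
|W|\le C(|P|+|q|+|\nabla q|).
\end{equation}

\begin{lem}\label{prop}
Given $a,D,\epsilon>0$ there is $\delta>0$ such that $|W|\le\delta$ on $B_g(x,a)$ implies $|W|\le\epsilon$ on $B_g(x,D)$.
\end{lem}
\begin{pf}
Take a sequence of solutions with $W\to0$ on $B_g(x_i,a)$. Pull back $(g,u/u(x_i),q)$ by $\exp_{x_i}$ to a ball of universal radius $r_0$. By Theorem \ref{chen} a subsequence converges smoothly. By the Bianchi identity, the divergence and curl of the electric and magnetic parts of the limiting $W$ are linear in $W$. Hence $|\Delta W|\le C(|W|+|\nabla W|)$ for these parts, and Aronszajn's unique continuation theorem gives $W\equiv0$. Thus $W\to0$ on $B_g(x_i,r_0/2)$. Now iterate a bounded number of times.
\end{pf}

By (\ref{red}), $R(g)=-6-6|q|^2$. The divergence-free tensor $G=Ric(g)-\frac12R(g)g-g$ therefore satisfies
\[
G=P+2q\otimes q+|q|^2g,\qquad\tr G=3|q|^2.
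\]
It follows that
\begin{equation}\label{divG}
\dv(G\nabla u)=u\langle G,P+g\rangle\ge u|P|^2-Cu|q|^2.
\end{equation}
For $q=0$ this is the identity used by Wang \cite{W}; compare \cite{HW}.

\subsection{A family of Lorentzian metrics}

For $\kappa\ge1$ let $g_\kappa=-u^2(dt+\kappa\theta)^2+g$. In the Ricci formulas of \cite[\S2.3]{Ch} the mixed components are linear in $d\theta$, so they still vanish. In the other components $d\theta$ enters quadratically. We obtain
\begin{equation}\label{kap}
Ric(g_\kappa)+3g_\kappa=2(\kappa^2-1)\big(|q|^2u^2(dt+\kappa\theta)^2+|q|^2g-q\otimes q\big)\ge0.
\end{equation}
In particular $Ric(g_\kappa)(v,v)\ge3$ for unit timelike $v$.

Suppose $f_\pm$ solves $|df_\pm\pm\kappa\theta|_{\bar g}=1$ locally, and let $n_\pm$ be the $g$-unit vector field dual to $u(df_\pm\pm\kappa\theta)$. The graph $t=\pm f_\pm$ is a null hypersurface of $g_\kappa$. Its generators project to integral curves of $n_\pm$ and have affine parameter $d\lambda=u\,ds=u^2d\bar s$, where $s,\bar s$ are the arclengths of $g,\bar g$. Their expansion is $\Theta_\pm=u^{-1}\dv n_\pm$, so
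\begin{equation}\label{sum}
\Theta_++\Theta_-=\Box(f_++f_-),\qquad\Box f:=u^{-1}\dv(u\nabla f).
\end{equation}
Let $J^2$ be the Jacobian, with respect to $dv_g$, of the flow of $n_+$ or $n_-$. Writing $'=d/d\lambda$, we have $\Theta=2J'/J$. The Raychaudhuri equation and (\ref{kap}) give
\begin{equation}\label{ray}
J''\le-(\kappa^2-1)u^{-2}|q|^2J.
\end{equation}

\subsection{The optical metric}

Let $b=\frac12\bar*d\theta$. This is the same 1-form as $q$, but we measure it with $\bar g$, so that $|q|=z|b|$. A product $\alpha*\beta$ denotes a universal bilinear expression in the metric $\bar g$. Equations (\ref{red}) become
\begin{equation}\label{opt}
\begin{split}
&2\bar\nabla^2z=-z(\bRic-2b\otimes b+4|b|^2\bar g),\\
&z\bar\Delta z=2z^2|b|^2-3(1-|dz|_{\bar g}^2),\qquad d(z^{-2}b)=0.
\end{split}
\end{equation}
So $S$ is totally geodesic, $\nu=\bar\nabla z$ is its inner unit normal, and $b=\frac12(*_hd\vartheta)\,dz$ on $S$.

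We need the conformal field equations of Friedrich \cite{Fr} for $\tilde g=z^2g_M$. The Weyl tensor $\tilde W$ vanishes at infinity. The tensor $z^{-1}\tilde W$ is smooth and $\tilde g$-divergence-free. At infinity, its components with one normal index are given by the Cotton tensor of $\gamma$. Let $K=(E,H)$ be its electric and magnetic parts, which are trace-free symmetric tensors on $\bar B$. By the curvature formulas for $\tilde g$, we can normalize them by constant factors so that
\begin{equation}\label{EH}
zE=\bRic^{\circ}+b*b,\qquad zH=\operatorname{Sym}\bar\nabla b,
\end{equation}
where $\circ$ is the trace-free part. The norm $|K|_{\bar g}$ is comparable to $z^{-3}|W|$. The divergence equation reads
\begin{equation}\label{DK}
\mathcal SK:=(\overline{\dv}E,\ \overline{\operatorname{curl}}E,\ \overline{\dv}H,\ \overline{\operatorname{curl}}H)=b*K.
\end{equation}
With $i,j$ tangential, the boundary values $E_{\nu i}$, $H_{\nu\nu}$, $H_{ij}$ are local expressions in $(h,\vartheta)$.

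Put $\mathcal R=(\bRic,\bar\nabla b)$ and $\Xi=(\bar R,db)$. Since $\overline{\dv}\,b=0$, (\ref{EH}) expresses $\mathcal R$ linearly in $zK$, $\Xi$ and $b*b$. Moreover
\begin{equation}\label{Xi}
\begin{split}
d\bar R&=6E(\bar\nabla z,\cdot)+b*\mathcal R+b*b*b,\\
\bar\nabla db&=dz*K+b*\mathcal R+b*b*b.
\end{split}
\end{equation}
The first line is the identity $d\bar R=6\,\overline{\dv}\,\bRic^\circ$. For the second, $\bar*db$ is a constant multiple of the mixed part of the Schouten tensor of $\tilde g$. The curl of the Schouten tensor is the divergence of $\tilde W$, which has the form $dz*K$. Take one of the two skew indices along $\partial_t$, and note that $\tilde\nabla_{\partial_t}$ acts on stationary tensors by multiplication with $b$.

Finally, $\mathcal R|_S$ is a local expression in $(h,\vartheta)$. Indeed, on $S$ we have $\bRic^\circ=b*b$, and the Gauss equation gives $\bar R$. Also $\bar\nabla b$ is skew on $S$, so it is determined by the tangential derivatives of $b$.

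\section{Causality}

Fix a causal filling with $\|\vartheta\|<1$. The function $f(x)=\inf\int_{x_0}^x(m\,d\bar s-\theta)$ is Lipschitz and satisfies $|\theta+df|_{\bar g}\le m$. By smoothing, for each $m'>m$ there is a smooth $f$ with $|\theta+df|_{\bar g}\le m'$.

Call $\kappa\ge1$ \emph{admissible} if $\kappa m<1$ and $\kappa\|\vartheta\|<1$. The Fermat length
\[
L_\kappa(c)=\bar L(c)-\kappa\int_c\theta
\]
then differs from a Finsler length by endpoint terms. So minimizers exist in $\bar B$, and inside $B$ they are projections of null geodesics of $g_\kappa$. Let $\ell(x,y)$ be the minimal $L_\kappa$-length from $x$ to $y$. Differential inequalities for nonsmooth functions are meant in Calabi's sense of upper support functions.

The first lemma is a form of the theorem of Gao and Wald \cite{GW} without a genericity assumption. We use the maximum principle as in \cite{Ga}.

\begin{lem}\label{short}
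If $\kappa$ is admissible and $y,y'\in S$, then $\ell(y,y')$ is attained by a curve in $S$.
\end{lem}
\begin{pf}
Let $e=\ell(y,\cdot)+\ell(\cdot,y')-\ell(y,y')\ge0$ and $x\in B$. After its last point on $S$, a minimizer from $y$ to $x$ has infinite affine length, because $\int z^{-2}d\bar s=\infty$. The light cone of a point on it at affine distance $\lambda$ before $x$ gives an upper support function of $\ell(y,\cdot)$ at $x$. By (\ref{ray}) its expansion is at most $2/\lambda$. The same holds for $\ell(\cdot,y')$. Hence $\Box e\le0$ by (\ref{sum}).

By the strong maximum principle, either $e>0$ in $B$ or $e\equiv0$. In the first case all minimizers lie in $S$. In the second, every point of the connected set $S$ lies on a minimizer. In both cases $y,y'$ have a Finsler midpoint in $S$. Repeated bisection gives the curve.
\end{pf}

Define $\tau_+(x)=\min_{y\in S}\ell(y,x)$, $\tau_-(x)=\min_{y\in S}\ell(x,y)$ and $\tau=\tau_++\tau_-$. By Lemma \ref{short}, every curve from $S$ to $S$ has $L_\kappa\ge0$. So $\tau\ge0$, and $\tau_\pm=0$ on $S$.

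Near $S$ the equations $|df_\pm\pm\kappa\theta|_{\bar g}=1$, $f_\pm|_S=0$, have smooth solutions whose characteristics enter $B$ with normal speed $a=(1-\kappa^2|\vartheta|^2)^{1/2}$. We call these characteristics, continued as geodesics, \emph{rays}. Since $f_\pm$ calibrates $L_\kappa$ near $S$, the minimizers for $\tau_\pm$ are rays. Normalize $J$ along rays by $dv_g=J^2ds\,dA_h$. Then $zJ$ is smooth and equals $a^{1/2}$ on $S$, so $J'=z^2dJ/d\bar s\to-a^{3/2}$ at $S$. By (\ref{ray}),
\begin{equation}\label{neg}
J'\le-a^{3/2}<0\quad\text{up to the first focal point.}
\end{equation}

Consequently $\Box\tau\le-c<0$ on each compact subset of $B$. At a focal point, a support function is obtained by replacing the initial value $0$ with $\epsilon\,d_h(\cdot,y)^2$, where $y$ is the foot of the ray. This does not affect (\ref{neg}). For a fixed filling and a fixed compact set, $c$ is uniform in $\kappa$ as long as $\kappa\|\vartheta\|$ stays away from $1$, since $J$ is then uniformly bounded on that set.

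\begin{lem}\label{myers}
Let $\kappa$ be admissible and $0<T<\tau(x)$. Every causal curve of $g_\kappa$ from $(0,x)$ to $(T,x)$ has proper length at most $\pi$. In particular $u\tau\le\pi$.
\end{lem}
\begin{pf}
Such a curve projects to a loop with $L_\kappa\le T$. This loop has bounded $\bar g$-length and lies in the compact set $\{\tau\ge\tau(x)-T\}\subset B$. Hence a longest such curve exists, and it is a timelike geodesic without interior conjugate points. By (\ref{kap}) and Myers' argument its length is at most $\pi$. Apply this to the orbit of $\partial_t$ to get the last statement.
\end{pf}

\begin{pf}[Proof of Theorem \ref{t2}]
Suppose $\|\vartheta\|<m<1$ and let $\kappa_*=1/m$. Every $\kappa\in[1,\kappa_*)$ is admissible. Choose the gauge so that $\theta(\nu)=0$ on $S$. Then $\kappa_*|\theta|_{\bar g}\le1-\delta$ on a collar $U$ of $S$, for some $\delta>0$. Compare $\tau$ with the solution of $\Box v=-c/2$ which vanishes on the boundary of a large compact domain. This gives $T>0$, independent of $\kappa$, such that $\tau>T$ outside $U$.

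There are arbitrarily long closed curves with arbitrarily small $L_{\kappa_*}$. To see this, add the differential of a Lipschitz function so that the integrand of $L_{\kappa_*}$ is nonnegative. Closed curves which almost attain $m$, run periodically, then contain arcs of any prescribed $\bar g$-length on which the integral is as small as we wish. On a sufficiently long arc, two of the points at times $0,\Lambda,2\Lambda,\dots$ are as close as we wish. Joining them gives a closed curve with $\bar L\ge\Lambda$.

Take such a curve $c$ with $L_{\kappa_*}(c)<\min\{T/2,\delta\bar L(c)\}$. It contains a point $x\notin U$. Choose an admissible $\kappa$ with $L_\kappa(c)\le T/2$; then $c$ does not meet $S$. Lift $c$ to a curve from $(0,x)$ to $(T,x)$ by
\[
dt+\kappa\theta=(1+\sigma)d\bar s,\qquad\sigma=\frac{T-L_\kappa(c)}{\bar L(c)}\ge\frac{T}{2\bar L(c)}.
\]
Its proper length is at least $(\min u)\sqrt{T\bar L(c)}$. For $\bar L(c)$ large this contradicts Lemma \ref{myers}.
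\end{pf}

From now until the end of Section 5 we consider causal fillings of pairs in $\mathcal D$. Constants $c,C$ depend only on $\mathcal D$. Fix $1<\kappa<\kappa'$ with $\kappa'\|\vartheta\|<1$ on $\mathcal D$. Both numbers are admissible by Theorem \ref{t2}. Rays and $\tau$ will refer to $\kappa$. Let $r=d_{\bar g}(\cdot,S)$.

\begin{lem}\label{comp}
The functions $z,r,\tau$ are uniformly comparable. A minimizing ray to $x$ has $\bar g$-length at most $Cr(x)$. On $S\times S$ we have $d_h\le C_1d_{\bar g}$.
\end{lem}
\begin{pf}
On curves from $S$ to $S$,
\[
L_\kappa=(1-\kappa/\kappa')\bar L+(\kappa/\kappa')L_{\kappa'}\ge c\bar L.
\]
Hence $cr\le\tau\le2r$, and the length bound follows. Lemma \ref{myers} gives $\tau\le\pi z$. Since $|dz|_{\bar g}=|p|\le C$, we have $z\le Cr$. Finally, Lemma \ref{short} gives $c\,d_h(y,y')\le\ell(y,y')+\ell(y',y)\le2d_{\bar g}(y,y')$.
\end{pf}

\section{Estimates near conformal infinity}

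\subsection{Preliminaries}

Fix a small $\rho_0=\rho_0(\mathcal D)>0$. For $y\in S$ define
\[
\rho(y)=\sup\{a\le\rho_0:\ |K|\le a^{-3}\text{ on }B_{\bar g}(y,a)\}.
\]
This function is positive and 1-Lipschitz. We shall bound it from below.

\begin{lem}\label{collar}
There is $c_0>0$ such that the normal exponential map of $\bar g$ embeds the collar $\{(y,r):0\le r\le c_0\rho(y)\}$, with $r$ equal to the distance to $S$. On the collar write $\bar g=dr^2+h_r$ and choose the gauge $\theta(\partial_r)=0$. Then the derivatives of order $j$ of $h_r$, $\theta$, $z/r$ are $O(\rho^{-j})$, and
\begin{equation}\label{exp}
\begin{split}
&h_r=h+r^2h_2+r^3h_3+O(r^4\rho^{-4}),\\
&\theta=\vartheta+r^2\theta_2+r^3\theta_3+O(r^4\rho^{-4}),\\
&|h_2|+|\theta_2|\le C,\qquad\tr_hh_3=-E(\nu,\nu)+O(1),\\
&|b|\le C(1+r^2\rho^{-3}),\quad|\bar\nabla K|\le C\rho^{-4},\quad dz=dr+O(r^2\rho^{-2}).
\end{split}
\end{equation}
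Along the ray from $y$ we have $J\le C/\bar s$ for $\bar s\le c_0\rho(y)$.
\end{lem}
\begin{pf}
Multiply $\bar g$ by $\rho(y)^{-2}$ and $z,t,\theta$ by $\rho(y)^{-1}$. This preserves $g_M$ and makes $|K|\le1$ on the unit ball about $y$. Pull everything back by the normal exponential map to a box $B_h(y,\frac12)\times[0,c_1]$. Use an adapted orthonormal frame which is parallel in the $r$-direction. Let $U$ collect the components of the coframe, the connection, $z$, $dz$, $b$ and $\Xi$. The structure equations and (\ref{opt}), (\ref{EH}), (\ref{Xi}) give a system
\begin{equation}\label{ode}
\partial_rU=\mathcal P(U,K)
\end{equation}
with $\mathcal P$ polynomial. The initial values are bounded, with all derivatives, in terms of $\mathcal D$. So for $c_1,\rho_0$ small, $U$ is bounded, $z\ge r/2$, and the coframe is close to a constant one.

The operator $\mathcal S$ has injective symbol. Hence $\|\nabla K\|_{L^6}\le C\|\mathcal SK\|_{L^6}$ for compactly supported $K$ on $\R^3$. The same holds on a half-space if $E_{\nu i}$, $H_{\nu\nu}$, $H_{ij}$ vanish on the boundary: reflect $E$ as a tensor and $H$ as a pseudotensor. Subtract an extension of the known boundary values, cut off, and absorb the small variation of the leading coefficients. Then (\ref{DK}) bounds $K$ in $W^{1,6}$ on a smaller box.

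If $K$ is bounded in $W^{j,6}$ with $j\ge1$, then so is $U$ by (\ref{ode}). Differentiating (\ref{DK}) tangentially, and recovering normal derivatives from the equation, we bound $K$ in $W^{j+1,6}$. So $K$ and $U$ are bounded with all derivatives on a fixed smaller box.

Take $c_0$ small compared with this box, and $r\le c_0$. A shortest geodesic from the image of $(y,r)$ to $S$ lifts to the box. The lift ends where $z=0$, that is, on the bottom face. Its length is at most $r$, so it is the vertical segment. This proves the embedding statement.

Now scale back and apply Taylor's formula. Use that $S$ is totally geodesic, that $b$ is normal on $S$, and that $b$ and $\mathcal R$ are bounded on $S$. By (\ref{EH}) and (\ref{Xi}), $\partial_r\bRic(\partial_r,\partial_r)=3E(\nu,\nu)+O(1)$ on $S$. The Jacobi equation gives $\tr_hh_3=-\frac13\partial_r\bRic(\partial_r,\partial_r)$. This proves (\ref{exp}). The bound for $J$ follows from the derivative bounds after decreasing $c_0$, since rays are uniformly transverse to $S$.
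\end{pf}

\subsection{An integral inequality}

Put $I=\int_S\rho^{-3}dA_h$, so that $I\ge c$. For $0<\eta<c_0/12$ let $\zeta=\chi(r/(\eta\rho(y)))$ on the collar and $\zeta=1$ elsewhere. Here $\chi$ is a fixed cutoff with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$.

\begin{lem}\label{upper}
We have $\displaystyle\int_B\zeta^2u(|P|^2+|q|^2)\,dv_g\le C\eta I+C_\eta I^{2/3}$.
\end{lem}
\begin{pf}
\emph{Step 1: the twist.} We first claim that
\begin{equation}\label{vol}
\int_{\{r\le1\}}\zeta^2z^{-2}d\bar v\le C\eta^{-2}\int_S\rho^{-2}.
\end{equation}
Every point lies on a minimizing ray, and $z^{-2}d\bar v=J^2d\bar s\,dA_h$. On the ray from $y$ we have $\zeta=0$ for $\bar s\le\eta\rho(y)/4$. After that $J\le C/(\eta\rho(y))$, by Lemma \ref{collar} and (\ref{neg}). The relevant rays have $\bar g$-length at most $C$ by Lemma \ref{comp}. This proves (\ref{vol}).

Write $\vartheta=\sum a_jdx_j$, where $x_j$ are the coordinates of $\R^3$. Since $d_h\le C_1d_{\bar g}$, the functions $a_j,x_j$ have uniformly $\bar g$-Lipschitz extensions from $S$ to $\bar B$. Smoothing these and cutting off, we get an extension $\theta'$ of $\vartheta$ with support in $\{r\le1\}$ and $|d\theta'|_{\bar g}\le C$. Integration in $r$ gives $\theta-\theta'=\alpha+df$ on the collar, with $|\alpha|_{\bar g}\le Cr(1+r^2\rho^{-3})$.

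Let $Y=\int\zeta^2u|q|^2dv_g=\int\zeta^2z^{-2}|b|^2d\bar v$. Since $z^{-2}b$ is closed,
\[
2Y=\int\zeta^2d\theta\wedge z^{-2}b=\int\zeta^2d\theta'\wedge z^{-2}b-\int d(\zeta^2)\wedge\alpha\wedge z^{-2}b.
\]
We estimate the first term by Cauchy--Schwarz and (\ref{vol}). By (\ref{exp}), the second is at most $C\int_S((\eta\rho)^{-1}+\eta^3\rho^{-3})$ in absolute value. H\"older's inequality now gives
\begin{equation}\label{Y}
Y\le C\eta^3I+C_\eta I^{2/3}.
\end{equation}

\emph{Step 2: the tensor $P$.} The conformal change formula and (\ref{opt}) give $G^\circ=\frac12\bRic^\circ+b*b$. Hence $G=\frac12zE+b*b$. Multiply (\ref{divG}) by $\zeta^2$ and integrate:
\[
\int\zeta^2u|P|^2dv_g\le CY+\int z^{-1}G(\bar\nabla z,\bar\nabla\zeta^2)\,d\bar v.
\]
On the support of $d\zeta$, (\ref{exp}) gives $z^{-1}G=\frac12E|_S+O(\eta\rho^{-3}+(\eta\rho)^{-1})$. There $\partial_r\zeta=O((\eta\rho)^{-1})$, while the tangential derivatives of $\zeta$ are $O(\rho^{-1})$. Therefore
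\begin{equation}\label{PE}
\int\zeta^2u|P|^2dv_g\le\frac12\int_SE(\nu,\nu)+C\eta I+C_\eta I^{2/3}.
\end{equation}

\emph{Step 3: the boundary term.} We use a quantitative form of the argument of Kelly and Wall \cite{KW}. The geodesics of $L_1$ in $S$, parametrized by $h$-arclength, form a magnetic flow on the unit tangent bundle. This flow preserves the Liouville measure. Its segments $c:[0,l]\to S$ are minimizing in $S$ for some $l=l(\mathcal D)$, and we may assume $\rho_0\le l$.

Let $\phi(s)=\sin(\pi s/l)$ and $\epsilon=\eta\min_c\rho$. By Lemma \ref{short}, the curve $(c(s),\epsilon\phi(s))$ is not shorter than $c$ for $L_1$. With (\ref{exp}) and $\sqrt{1+x}\le1+x/2$, this gives
\[
0\le C\epsilon^2+\epsilon^3\int_0^l\phi^3\big(\tfrac12h_3(\dot c,\dot c)-\theta_3(\dot c)\big)ds+C\epsilon^3\eta\int_c\rho^{-3}.
\]
As $\rho$ is 1-Lipschitz, $(\min_c\rho)^{-2}\le C\int_c\rho^{-3}$. Divide by $\epsilon^3$ and average over all $c$. The term with $\theta_3$ is odd and drops out, while $\frac12h_3(\dot c,\dot c)$ averages to $\frac14\tr_hh_3$. Hence
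\[
\int_SE(\nu,\nu)\le C+C\eta^{-1}I^{1/2}+C\eta I.
\]
Together with (\ref{Y}) and (\ref{PE}) this proves the lemma.
\end{pf}

\subsection{A priori estimate}

We now absorb the right side of Lemma \ref{upper} into the left, in the spirit of Cheeger and Tian \cite{CT}.

\begin{thm}\label{rho}
There is $\rho_*=\rho_*(\mathcal D)>0$ such that $\rho\ge\rho_*$.
\end{thm}
\begin{pf}
Let $A=2C_1+2$. Call $y$ a \emph{center} if $\rho\ge\rho(y)/2$ on $B_h(y,A\rho(y))$. For a center put $\rho_y=\rho(y)$ and
\[
Q_y=B_h(y,\rho_y/2)\times[c_0\rho_y/4,\,c_0\rho_y/2].
\]
Then $\zeta=1$ on $Q_y$. We claim that if $\rho_y<\rho_0$, then
\begin{equation}\label{box}
\int_{Q_y}u(|P|^2+|q|^2)\,dv_g\ge c/\rho_y.
\end{equation}

Indeed, there is $x$ with $d_{\bar g}(x,y)\le\rho_y$ and $|K|(x)\ge\rho_y^{-3}$. A nearest point $y'\in S$ satisfies $d_h(y,y')\le2C_1\rho_y$, so $\rho(y')\ge\rho_y/2$. By the bound on $\bar\nabla K$ we can move $x$ along the normal geodesic from $y'$ so that $r(x)\ge c\rho_y$ and $|K|(x)\ge\frac12\rho_y^{-3}$. Lemma \ref{comp} then gives $|W|(x)\ge c$. It also shows that $x$ is at bounded $g$-distance from $Q_y$: follow the normal geodesic to height $c_0\rho_y/4$, and then move horizontally in the collar. By Lemma \ref{prop}, $|W|\ge c$ somewhere near the middle of $Q_y$. On $Q_y$ the metric $g$ has uniformly bounded geometry and $u$ is comparable to $1/\rho_y$. So (\ref{WP}) and the derivative bounds give (\ref{box}).

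If a point is not a center, move to a point within distance $A\rho$ where $\rho$ is less than half as large. Starting from any $y'$, this process ends at a center $y$ with $\rho(y)\le\rho(y')$ and $d_h(y,y')\le2A\rho(y')$.

Choose a maximal family of centers $y_j$ for which the balls $B_h(y_j,\rho(y_j))$ are disjoint. The ball of any center $y$ meets that of some $y_j$, and then $\rho(y_j)\le2\rho(y)$ because $y_j$ is a center. So for each $y'$ there is $j$ with $\rho(y_j)+d_h(y',y_j)\le C\rho(y')$. Hence
\[
I\le C\sum_j\int_S\big(\rho(y_j)+d_h(\cdot,y_j)\big)^{-3}\le C\sum_j\rho(y_j)^{-1}.
\]
The terms with $\rho(y_j)=\rho_0$ add up to at most $C$. By (\ref{box}) and Lemma \ref{upper},
\[
I\le C+C\eta I+C_\eta I^{2/3},
\]
with $C$ independent of $\eta$. Taking $\eta$ small gives $I\le C$. Since $\rho$ is 1-Lipschitz, $I\ge c/\min\rho$, and the theorem follows.
\end{pf}

\section{Interior estimates}

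It remains to bound $z$ from above. We show that a very deep region would be close in measure to a line times a negatively curved surface, and that it would be cut off by spheres. These two properties are incompatible.

\subsection{An integral estimate}

Let $r_1=c_0\rho_*$ and $e=|\nabla p|^2+|q|^2$.

\begin{lem}\label{int}
We have $\int_{\{r\ge r_1\}}e\,dv_g\le C$.
\end{lem}
\begin{pf}
Consider the part of a minimizing ray between $\bar s=r_1/2$ and its cut point, with affine parameter $\lambda\in[0,\lambda_1]$. There $J\le J(0)\le C$ and $J'<0$, so
\[
\int_0^{\lambda_1}(\lambda_1-\lambda)(-J'')\,d\lambda=J(0)-J(\lambda_1)+\lambda_1J'(0)\le C.
\]
Except on the last unit of $g$-length we have $\lambda_1-\lambda\ge cu$, because $|p|\le C$. Hence (\ref{ray}) and $\kappa>1$ give $\int|q|^2J^2ds\le C$. Integrating over $S$, we get $\int_{\{r\ge r_1/2\}}|q|^2dv_g\le C$.

By (\ref{red}),
\begin{equation}\label{pe}
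D:=\dv p=3-|p|^2-2|q|^2,\qquad Ric(g)=\nabla p+p\otimes p-3g+O(|q|^2).
\end{equation}
It follows that $Ric(p,p)=\frac12\dv(|p|^2p)-\frac92D+\frac32D^2+O(|q|^2)$. Insert this into the Bochner identity $\dv(\nabla_pp-Dp)=|\nabla p|^2-D^2+Ric(p,p)$ to get
\[
\dv\big(\nabla_pp-Dp-\tfrac12|p|^2p+\tfrac92p\big)=|\nabla p|^2+\tfrac12D^2+O(|q|^2).
\]
The vector field on the left is bounded. Integrate against a cutoff which varies only in $\{r_1/2\le r\le r_1\}$, a region of bounded volume.
\end{pf}

\subsection{The level sets of $\tau$}

The next lemma is a localized form of topological censorship; compare \cite{GSWW}. Its second part uses the Sard argument for minima of smooth functions from \cite{BDDR}.

\begin{lem}\label{sph}
For every $a>0$ the set $\Omega_a=\{\tau<a\}$ is simply connected. Outside a closed null set of values $a>0$, the components of $\{\tau=a\}$ are spheres. On any compact set of such values, the same holds for the level sets of a sufficiently fine mollification of $\tau$, and these are smooth.
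\end{lem}
\begin{pf}
A \emph{chord} is a curve from $S$ to $S$. Chords with $L_\kappa<a$ lie in $\Omega_a$ and cover it, so $\Omega_a$ is connected. Since $S$ is simply connected, such chords define elements of $\pi_1(\Omega_a)$.

These elements generate the group. Indeed, subdivide a loop finely by points $x_i$, and choose minimizers $\alpha_i$ from $S$ to $x_i$ and $\beta_i$ from $x_i$ to $S$. The loop is a product of the chords $\alpha_i[x_i,x_{i+1}]\beta_{i+1}$ and the inverses of the chords $\alpha_i\beta_i$. All of these have length less than $a$.

If $\pi_1(\Omega_a)\ne1$, there is therefore a shortest nontrivial chord. As all chords have nonnegative length, we may assume that it meets $S$ only at its ends. It is then a ray from both ends, with no interior focal points. Near an interior point $x$, the two families of rays define smooth functions $f_\pm$, and $f_++f_-$ has a local minimum at $x$. This contradicts (\ref{sum}) and (\ref{neg}).

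Each shortest chord through $x\in B$ determines a covector at $x$, the first variation of its length when $x$ is moved. Call $x$ critical if $0$ is in the convex hull of these covectors. The critical set is closed in $B$. Let $\Phi(x,v)$ be the length of a broken geodesic chord through $x$ with further vertices $v$. Near a finely subdivided shortest chord, $\Phi$ is smooth and $\Phi\ge\tau$. By Carath\'eodory's theorem, a critical value of $\tau$ is a critical value of the smooth function
\[
(x,\mu,v_1,\dots,v_4)\mapsto\sum\mu_j\Phi(x,v_j),\qquad\sum\mu_j=1,
\]
for some number of vertices. By Sard's theorem these values form a null set.

Near a noncritical level there is a smooth vector field along which $\tau$, and hence its fine mollifications, increase at a definite rate. Their level sets are cross-sections of the same flow. So $\{\tau\le a\}$ is a compact simply connected 3-manifold, and its boundary consists of spheres.
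\end{pf}

\begin{lem}\label{disc}
There is a universal $\delta>0$ with the following property. Let $f$ be a piecewise smooth map of a disc into $(B,g)$ with area at most $\delta^2$ and boundary length at most $\delta$. Then its boundary loop, based at $x$, lifts under $\exp_x$ to a closed loop at $0$. Moreover $f$ is homotopic relative to the boundary, within distance 1 of its image, to the image of the linear cone over the lift.
\end{lem}
\begin{pf}
Choose $\delta<1/100$ so that every $\exp_x$ is a 2-bi-Lipschitz immersion on the ball of radius $100\delta$. Call a disc of perimeter at most $10\delta$ \emph{trivial} if the conclusion holds for it. By continuity this does not depend on the base point. If such a disc is cut by an arc into two trivial discs, it is trivial: lift both cones from a point of the arc and use the convexity of the ball.

After a small perturbation, the pull-back of $g$ is dominated by a smooth Riemannian metric with almost the same area and perimeter. Parametrize it conformally by a square. By Cauchy--Schwarz, any subrectangle can be cut in the middle third of its longer side by a segment of length at most $2\delta$ in this metric. Repeating this gives arbitrarily small rectangles, with all perimeters along the way at most $8\delta$. Sufficiently small rectangles are trivial. Hence so is the square.
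\end{pf}

\subsection{Proof of Theorem \ref{t3}}

Let $z$ attain its maximum at $x_0$. Put $Z=\{e\ge\epsilon_0\}$ for a small universal $\epsilon_0$. By (\ref{pe}), outside $Z$ the function $|p|^2$ is close to $3$, the tensor $Ric(g)$ is close to $p\otimes p-3g$, and the level surfaces of $z$ are almost totally geodesic. So $|p|\ge1$ there, and these surfaces have Gauss curvature between $-4$ and $-2$.

\emph{Step 1: a separating family of spheres.} For $T>0$ we have $|\log(z/T)|\le C_2$ near $U=\{T\le\tau\le2T\}$. Put $R=C_2+3$. Choose $\Lambda$, independent of $T$, so that the $(R+5)$-neighborhood of $U$ for $g$ lies in $\{T/\Lambda\le z\le\Lambda T\}$.

Let $\epsilon>0$ be small, and suppose that $z(x_0)$ is very large in terms of $\epsilon$ and $\mathcal D$. By Lemma \ref{int} there is $T$ with
\[
\Lambda T<z(x_0),\qquad\int_{\{T/\Lambda\le z\le\Lambda T\}}e\,dv_g\le\epsilon.
\]
Since $e$ is uniformly Lipschitz, $e\ge\epsilon_0/2$ on a ball of fixed radius about each point of $Z$. By the Bishop--Gromov inequality and a covering argument, the points near $U$ within distance $R+3$ of $Z$ have total volume at most $C\epsilon$.

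Let $\sigma$ be a smooth 2-Lipschitz function with $|\sigma-d_g(\cdot,Z)|\le1$. We have $|\nabla\tau|\le CT$ near $U$. The coarea formula and Lemma \ref{sph} give a union $\Sigma$ of smooth spheres which separates $x_0$ from $S$ and satisfies
\[
\operatorname{Area}(\Sigma\cap\{\sigma\le R+2\})\le C\epsilon.
\]
By coarea again, some regular level $\sigma=\sigma_0\in(R+1,R+2)$ cuts $\Sigma$ along circles of total length at most $C\epsilon$. Call the pieces with $\sigma\ge\sigma_0$ \emph{good} and the others \emph{bad}.

Move the points with $\sigma\ge R+1$ along the gradient lines of $z$ to the surface $N=\{z=T\}\setminus Z$. Cut off this motion where $\sigma\le R$. The tracks have length at most $C_2$ and stay at distance at least 2 from $Z$. We get a uniformly Lipschitz map $f$, homotopic in $B\setminus\{x_0\}$ to the inclusion of $\Sigma$. It sends the good pieces into $N$. The bad pieces still have total area at most $C\epsilon$, and the circles have total length at most $C\epsilon$.

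\emph{Step 2: each sphere is null-homotopic in $B\setminus\{x_0\}$.} Suppose a piece $D$ is a disc, with boundary $c$ whose image has length $l$. We claim that $f|_D$ is homotopic relative to $c$, avoiding $x_0$, to a disc in $N$ of area at most $Cl^2$ and diameter at most $Cl$.

If $D$ is bad, apply Lemma \ref{disc} and project the cone to $N$ along gradient lines.

If $D$ is good, lift it to the universal cover $\tilde N$ of its component of $N$. This is a plane of negative curvature. It has no simple geodesic loop, by the Gauss--Bonnet theorem. The unit ball about a point of the lifted circle is relatively compact, so the injectivity radius there is bounded below. The geodesic cone over the lifted circle is the required disc, since $\tilde N$ is contractible. This proves the claim.

Replace $D$ by the small disc and merge it with the adjacent piece. A good piece still maps into $N$. The total area of the bad pieces stays below $C\epsilon+C\sum l^2\le C\epsilon$ throughout. As long as a circle remains, some piece is a disc, so we can remove all circles. In the end each sphere either maps into the aspherical surface $N$ or has area at most $C\epsilon$. In the second case Lemma \ref{disc} applies, with constant boundary. So each sphere is null-homotopic in $B\setminus\{x_0\}$.

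This is impossible, because $\Sigma$ separates $x_0$ from $S$. Hence $z\le C$. Theorems \ref{chen} and \ref{rho} give the second estimate in (\ref{main}).

\emph{Step 3: compactness.} On the collar $\{r\le r_1\}$ all derivatives are bounded by Lemma \ref{collar}. The rest of $B$ lies within bounded $g$-distance of $\{r=r_1\}$. By Theorem \ref{chen} and volume comparison it has bounded geometry, including a lower bound on the injectivity radius. By the Cheeger--Gromov theorem, after diffeomorphisms which agree with Fermi coordinates near $S$, a subsequence of $(\bar g,z,d\theta)$ converges smoothly on $\bar B$.

Choose convergent primitives of $d\theta$ which restrict to $\vartheta$ on $TS$ and annihilate $\nu$. They differ from $\theta$ by $df$ with $f|_S=0$. The limit is a filling. It is causal by Theorem \ref{t2}, since $m$ is continuous under uniform convergence of $(\bar g,\theta)$. \hfill$\Box$

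\section{Existence}

\subsection{Preliminaries}

Let $h_0$ be the round metric, $h_s=(1-s)h_0+sh$ and $\vartheta_s=s\vartheta$. For $0\le s\le1$,
\[
h_s-\vartheta_s\otimes\vartheta_s\ge(1-s)h_0+s(h-\vartheta\otimes\vartheta)>0.
\]
So $|\vartheta_s|_{h_s}<1$ for $s$ in an open interval containing $[0,1]$. Let $\gamma_s$ be the corresponding metric (\ref{bd}).

In this section $r$ is a fixed collar coordinate on $\bar B$. Let $g^s$ be the tensor $r^{-2}(dr^2+\gamma_s)$, cut off away from $S$. All tensors on $M$ are stationary. We use the weighted H\"older spaces $C^{k,\alpha}_\delta=r^\delta C^{k,\alpha}$ of \cite{Lee}, defined with a fixed conformally compact Riemannian metric, and we take $\delta=\frac12$. After a gauge transformation, a filling of $\gamma_s$ satisfies $g_M-g^s\in C^\infty_1$. We always normalize fillings in this way.

\begin{lem}\label{fred}
For a causal filling, consider the following operators from $C^{k+2,\alpha}_\delta$ to $C^{k,\alpha}_\delta$. On symmetric 2-tensors, $\Delta_L+6$ is Fredholm of index zero, and it is invertible for anti-de Sitter space. On vector fields, $\Box-3$ is invertible. Here $\Delta_L$ is the Lichnerowicz operator and $\Box=\nabla^a\nabla_a$, both of $g_M$.
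\end{lem}
\begin{pf}
In horizontal frames, these operators differ from those of $-u^2dt^2+g$ by terms of order at most one with coefficients $O(r)$. Such terms are compact. The substitution $t=i\varphi$ turns the latter operators into those of the asymptotically hyperbolic metric $u^2d\varphi^2+g$ on $S^1\times B$, acting on invariant tensors. By \cite[Theorem C, Propositions D, E]{Lee} these are Fredholm of index zero for weights in $(0,3)$ and $(-1,4)$ respectively, with kernel equal to the $L^2$ kernel. For a hyperbolic metric the $L^2$ kernel of $\Delta_L+6$ vanishes \cite[Theorem A]{Lee}.

Suppose $\Box V=3V$. Improving the weight step by step gives $V\in C^\infty_2$. We have $\Box\dv V=6\dv V$, so $\dv V=0$ by the maximum principle. Then $F=dV^\flat$ satisfies the Proca equation $\nabla^aF_{ab}=6V_b$. We argue as in \cite{Be}. The stress tensor
\[
\mathcal T_{ab}=F_{ac}F_b{}^c-\tfrac14F_{cd}F^{cd}g_{ab}+6\big(V_aV_b-\tfrac12V_cV^cg_{ab}\big)
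\]
is positive on every pair of future timelike vectors at points where $V\ne0$. With $X=\partial_t$ and $\psi=V_aX^a$, stationarity gives $X^aF_{ac}=-\nabla_c\psi$. Hence
\[
X^a\mathcal T_{ab}=\nabla^c(\psi F_{cb})-\tfrac12X_b\nabla^a(F_{ac}V^c).
\]
The flux of the right side through a spacelike cross-section reduces to boundary terms of size $r^{-3}|V||F|$, which tend to zero. So $V=0$.
\end{pf}

Let $\mathcal G$ be the group of gauge transformations for which $f$ and $\phi-id$, together with all their derivatives along the fields $r\partial_i$, are $O(r^{1+\delta})$. Let $\mathcal E$ be the set of pairs $(s,g_M)$ such that $g_M$ is $\mathcal G$-equivalent to a causal filling of $\gamma_s$. We topologize $\mathcal E$ by $s$ and the $C^{2,\alpha}_\delta$ norm of $g_M-g^s$. Put $\mathcal M=\mathcal E/\mathcal G$.

The action of $\mathcal G$ is free, because an isometry of $\bar g$ which fixes $S$ is the identity. It is also proper. Indeed, suppose that $g_i$ and $(f_i,\phi_i)^*g_i$ both converge. The Christoffel symbols of the optical metrics are $O(r^{\delta-1})$, and so is $\partial^2\phi_i$, by their transformation law. Also $d\phi_i=id$ on $S$. So a subsequence of $\phi_i$ converges in $C^1$, and the same law gives convergence in the weighted norm. The relation between the 1-forms $\theta$ then gives convergence of $f_i$. In particular $\mathcal M$ is Hausdorff. By Theorem \ref{t3}, its part over a compact interval of $s$ is sequentially compact.

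Call a solution \emph{non-degenerate} if every solution in $C^\infty_\delta$ of the linearization of (\ref{EE}) has the form $\mathcal L_\xi g_M$ with $\xi\in C^\infty_\delta$. This property is $\mathcal G$-invariant.

\subsection{Local structure of the set of solutions}

Fix a causal filling $g_0$ of $\gamma_{s_0}$ and put $g_0^s=g_0+g^s-g^{s_0}$. For $g_M=g_0^s+k$, let $V$ be the $g_M$-trace of the difference of the connections of $g_M$ and $g_0^s$. Consider DeTurck's equation
\begin{equation}\label{dt}
\mathcal Q(s,k):=Ric(g_M)+3g_M-\tfrac12\mathcal L_Vg_M=0.
\end{equation}
It is elliptic on stationary tensors. Since $\mathcal Q(s,0)=O(r)$, the map $\mathcal Q:\R\times C^{2,\alpha}_\delta\to C^{0,\alpha}_\delta$ is real analytic near $(s_0,0)$. Its derivative in $k$ at that point is $\frac12(\Delta_L+6)$.

\begin{lem}\label{reg}
Solutions of (\ref{dt}) near $(s_0,0)$ have $V=0$ and belong to $\mathcal E$.
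\end{lem}
\begin{pf}
Schauder estimates give $k\in C^\infty_\delta$. The Bianchi identity gives $\Box V+Ric(V)=0$. This operator is close to the invertible one of Lemma \ref{fred}, so $V=0$ and (\ref{EE}) holds. The conditions that $\partial_t$ be timelike and that $m<1$ are open. For smoothness at infinity we follow \cite{CDLS}; see also \cite[\S7]{CD}.

Take difference quotients of $k$ along the flow of a smooth vector field tangent to $S$. They satisfy linear equations with right sides bounded in $C^{0,\alpha}_\delta$. The coefficients differ by $O(r^\delta)$ from those of the linearization at $g_0^s$, which is Fredholm as in Lemma \ref{fred}. So the quotients are bounded in $C^{2,\alpha}_\delta$. By iteration, all tangential derivatives of $k$ lie in $C^\infty_\delta$.

Now (\ref{dt}) is a system of ordinary differential equations in $r\partial_r$ with constant indicial roots, up to terms which gain a factor $r^\delta$. No root has real part in $(0,3)$. Repeated integration gives a polyhomogeneous expansion of $k$, in which the only terms below order 3 are multiples of $r$ and $r^2$.

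As in the last step of \cite{CDLS}, pass to the Fermi coordinates of the geodesic defining function of $(B,g)$. Then remove $\theta(\partial_r)$ by a shift of $t$. This is a transformation in $\mathcal G$, and it gives $g_M=r^{-2}(dr^2+\gamma(r))$ with $\gamma(r)$ polyhomogeneous. The Fefferman--Graham equations \cite{FG} do not depend on the signature. Their indicial polynomial is $a(a-3)$ on the trace-free part. The trace satisfies two equations, with polynomials $a(a-6)$ and $a(a-2)$. So the first term which is not an integer power of $r$ could only be $r^3\log r$. Its coefficient vanishes by parity. Hence $\gamma(r)$ is smooth.
\end{pf}

\begin{lem}\label{chart}
A neighborhood of $[g_0]$ in $\mathcal M$ is homeomorphic, preserving $s$, to the zero set of a real analytic map $\Phi(s,w)$ from an open subset of $\R\times\R^n$ to $\R^n$. The non-degenerate solutions correspond to the points with $\det\partial_w\Phi\ne0$.
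\end{lem}
\begin{pf}
By Lemma \ref{fred} and the analytic Lyapunov--Schmidt reduction, the zero set of $\mathcal Q$ has this form. By Lemma \ref{reg} it maps continuously to $\mathcal M$.

The condition $V=0$ says that the identity is a harmonic map from $g_M$ to $g_0^s$. The linearization of the harmonic map equation at $g_0$ is $\Box-3$. By the implicit function theorem, each element of $\mathcal E$ near $g_0$ is brought into the gauge $V=0$ by a unique element of $\mathcal G$ near the identity, which depends continuously on it. So the map to $\mathcal M$ is open. Since the action is free and proper, the uniqueness also makes the map injective near $g_0$.

Near $g_0$ the operator $\xi\mapsto DV(\mathcal L_\xi g_M)$ remains invertible. Together with the linearized Bianchi identity, this identifies $\ker D_k\mathcal Q$ with the space of linearized solutions modulo Lie derivatives. This proves the last statement.
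\end{pf}

\subsection{Proof of Theorem \ref{t1}}

Over $s=0$ the space $\mathcal M$ has exactly one point. Indeed, if $\vartheta=0$, then $b$ and $\bar\nabla b$ vanish on $S$. So $z^{-2}b$ is smooth on $\bar B$, and
\[
2\int_Bz^{-2}|b|^2d\bar v=\int_Bd(\theta\wedge z^{-2}b)=0.
\]
Thus the filling is static. By \cite[Theorem 1]{W}, a conformally compact static solution on a spin manifold, for which $u^{-1}$ is a defining function and $u^{-2}g$ restricts to the unit round sphere, is anti-de Sitter space. It is non-degenerate by Lemma \ref{fred}.

We now count solutions modulo two, using analyticity as in the global bifurcation theory of Dancer and Buffoni--Toland \cite{BT}. Let $\mathcal N\subset\mathcal M$ be the set of non-degenerate solutions, and let $n(s)$ be the number of its points over $s$.

Complexify a chart of Lemma \ref{chart} at its center. The irreducible components of the germ $\{\Phi=0\}$ on which $\det\partial_w\Phi\not\equiv0$ are curves. On each of them, the determinant vanishes at most at the center. By the Puiseux parametrization, the real points of such a curve consist of the center alone or of two half-branches. So in a punctured neighborhood of any point of $\mathcal M$, the set $\mathcal N$ consists of an even number of arcs, on each of which $s$ is strictly monotone.

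Fix $s_0$. The fiber of $\overline{\mathcal N}$ over $s_0$ is discrete and sequentially compact, hence finite. By compactness again, for $s\ne s_0$ near $s_0$ all points of $\mathcal N$ over $s$ lie on the arcs issuing from this fiber. So $n(s)$ is finite and constant on each side of $s_0$, and the two values have the same parity. Near $s=0$ we have $n(s)=1$. Hence $n(s)$ is odd for all but finitely many $s\in[0,1]$. Letting $s\to1$ and using Theorem \ref{t3}, we obtain a causal filling of $(h,\vartheta)$.

Along a geodesic $(t(\lambda),x(\lambda))$ of this filling, $\varepsilon=u^2(\dot t+\theta(\dot x))$ and $|\dot x|_g^2-\varepsilon^2u^{-2}$ are constant. Since $u\ge c$, the speed $|\dot x|_g$ is bounded. As $g$ is complete, $x$ stays in a compact set and $\dot t$ stays bounded on finite intervals. So $g_M$ is geodesically complete.

Finally, suppose that the data are axisymmetric. The rotations then act continuously on each fiber of $\mathcal M$. Non-degenerate points are isolated in their fibers, so they are fixed, and so are their limits. Thus each rotation of $S$ extends to an isometry of our filling which commutes with $\partial_t$. The extension is unique, so we obtain a circle action. \hfill$\Box$

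\end{document}
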